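# Uniqueness and nondegeneracy of ground states for the Benjamin equation and for equations with higher order dispersion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the even and the odd Morse indices of symmetric solutions of $m(D)u=u^p$ on the line, where $p\ge2$ is an integer and the symbol $m$ need not be monotone. As an application we prove that the ground state is unique up to symmetries and nondegenerate for the Benjamin equation and the Kawahara equation, at every speed for which the symbol is positive, and for $(-\partial_x^2)^su+u=u^p$ with $1<s\le2$. In particular, the primary homoclinic orbit of $u''''+Pu''+u-u^2=0$ is transversal for every $P<2$. The argument also applies to the discrete nonlinear Schrödinger equation and the area preserving Hénon map.

**Key words:** ground state, uniqueness, nondegeneracy, even and odd Morse index, Benjamin equation, transversal homoclinic orbit.

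## 1 Introduction and main results

Let $p\ge2$ be an integer and $D=-i\partial_x$. Functions of $x$ are real valued unless stated otherwise. We normalize the Fourier transform by $u(x)=\int\hat u(\xi)e^{ix\xi}d\xi$, so that products become convolutions. Let
$$m(\xi)=1+\sum_{j=1}^Ja_j|\xi|^{\alpha_j},\qquad a_j\in\mathbb R,\quad 0<\alpha_j\le4,$$
and assume the following conditions.

**(M1)** $a_j(\alpha_j-2)\ge0$ for every $j$.

**(M2)** There is $\kappa>0$ such that $m(\xi)\ge\kappa(1+\xi^2)$ for all $\xi$.

We study the problem
$$m(D)u=u^p,\qquad u\in H^1(\mathbb R)\setminus\{0\}.\tag{1.1}$$
The main examples are
$$m(\xi)=\xi^2-2\gamma|\xi|+1,\qquad 0<\gamma<1,\tag{1.2}$$
$$m(\xi)=\xi^4-P\xi^2+1,\qquad P<2,\tag{1.3}$$
$$m(\xi)=|\xi|^{2s}+1,\qquad 1<s\le2.\tag{1.4}$$
For $p=2$, the first two give the rescaled profiles of solitary waves of the Benjamin equation and the Kawahara equation. The second also describes the localized buckling of an elastic strut.

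In 1992 Benjamin [6] derived his equation as a model for interfacial waves with strong surface tension. Solitary waves for $0<\gamma<1$ were constructed by Benjamin [7], Chen and Bona [13], and Angulo Pava [5]. In 1999 Albert, Bona and Restrepo [3] continued the KdV soliton to small $\gamma$ and followed it numerically towards $\gamma=1$. Abdallah, Darwich and Molinet [1] proved uniqueness of minimizers at high speeds, which correspond to small $\gamma$.

For (1.3) with $p=2$, Amick and Toland [4] proved in 1992 that there is exactly one even homoclinic solution when $P\le-2$. In 1996 Buffoni, Champneys and Toland [10] showed that it is transversal, so that it persists for $P$ slightly above $-2$. Their computations indicate that this *primary branch* continues without degeneracy up to $P=2$. Buffoni and Séré [11] gave a criterion for chaos which avoids transversality. Near $P=2$ the splitting of the invariant manifolds is exponentially small, and the asymptotic analysis of Gaivão and Gelfreich [18] involves a constant that is evaluated numerically. For other powers, and the uniqueness theory in the range $P\le-2$, see [8].

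There are two general approaches to nondegeneracy. Albert's criterion [2] requires total positivity of a Fourier transform, which is usually checked on explicit solutions. Frank and Lenzmann [16] proved uniqueness and nondegeneracy for $|\xi|^{2s}+1$ with $0<s<1$. Their argument relies on positivity of the heat kernel, which fails for (1.2)–(1.4). To our knowledge, uniqueness and nondegeneracy have remained open for these three families outside the ranges above and their small perturbations.

Our starting point is Zhang's work [22] on minimal periods of brake orbits. He splits the linearized reversible system into two boundary value problems, with indices $i_{L_0}$ and $i_{L_1}$, and controls their difference by a quadratic form at the symmetry point [22, Theorem 2.3]. Together with monotonicity of the index, and the fact that the velocity of the orbit is a null vector of the second problem, this transfers information from one problem to the other. We carry this idea over to (1.1). The difference of the two problems now consists of one boundary value and a nonlocal term, and (M1) makes the nonlocal term semipositive. The odd problem can be analyzed exactly in Fourier space, and the comparison then determines the even one.

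Three other ingredients have earlier sources. Replacing $\hat u$ by $|\hat u|$ and examining the equality case is the method of Bugiera, Lenzmann and Sok [12]. Lemma 2.1 is a known reflection positivity inequality; compare [17, 21]. Deducing uniqueness from nondegeneracy by deforming the operator follows [16].

**Definition 1.1.** Put $\mathcal A(u)=2\pi\int m|\hat u|^2d\xi$. A *ground state* is a solution of (1.1) whose action $\frac12\mathcal A(u)-\frac1{p+1}\int u^{p+1}dx$ is least among all solutions of (1.1). A solution is *Fourier positive* if $\hat u\ge0$.

Our main results are as follows.

**Theorem 1.1.** *Assume (M1) and (M2). Then (1.1) has exactly one Fourier positive solution $Q$. It is even, $\hat Q>0$, and the following hold.*

*(i) The ground states are exactly the translates of $Q$ if $p$ is even, and the translates of $\pm Q$ if $p$ is odd.*

*(ii) The operator $L=m(D)-pQ^{p-1}$ on $L^2(\mathbb R)$ has exactly one negative eigenvalue, counted with multiplicity, and $\ker L=\mathbb RQ'$.*

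For Schrödinger equations we have the following consequence.

**Corollary 1.1.** *Let $p$ be odd. The complex valued ground states of $m(D)\psi=|\psi|^{p-1}\psi$ are exactly the functions $e^{i\vartheta}Q(\cdot-x_0)$. The operator $L_-=m(D)-Q^{p-1}$ is nonnegative, and its kernel is spanned by $Q$.*

**Remark 1.1.** Uniqueness cannot hold among all solutions, since multi-pulse solutions exist [10]. Theorem 1.1 verifies the spectral hypothesis of the stability theory of solitary waves. We do not determine the sign in the accompanying slope condition, and we do not treat noninteger $p$.

**Theorem 1.2.** *For (1.2) and (1.3), $Q\in H^1(\mathbb R)$ depends real analytically on $\gamma\in(0,1)$ and on $P<2$ respectively. If $\varepsilon=1-\gamma$, respectively $\varepsilon=2-P$, is small, then*
$$\|Q\|_\infty\le C\varepsilon^{1/(2p-2)}.$$

Thus for $p=2$ the Amick–Toland solution lies on a branch without folds or bifurcations, which shrinks to the origin as $P\to2$.

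**Corollary 1.2.** *For every $P<2$, $Q$ is a homoclinic orbit of $u''''+Pu''+u=u^p$ along which the stable and unstable manifolds of the origin are transversal in the zero energy level. If $|P|<2$, this level contains suspended horseshoes on any number of symbols.*

The method also applies to the lattice equation
$$u_n-\epsilon(u_{n+1}-2u_n+u_{n-1})=u_n^p,\qquad u\in\ell^2(\mathbb Z)\setminus\{0\}.\tag{1.5}$$

**Theorem 1.3.** *For every $\epsilon>0$, (1.5) has a unique ground state up to integer translations, and up to sign if $p$ is odd. It is symmetric about a lattice site, has Morse index one, and its linearization is invertible. For $p=2$ it gives a transversal homoclinic orbit of the Hénon map $x_{n+1}+x_{n-1}=a-x_n^2$, for every $a>-1$.*

**Remark 1.2.** Transversal symmetric homoclinic orbits of this map were obtained for $a$ away from $-1$ in [9, 15, 20], and the limit $a\to-1$ is studied in [19].

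In Section 2 we compare the even and the odd index. In Section 3 we compute both for Fourier positive solutions and derive a compactness estimate. Section 4 proves Theorem 1.1 and Corollary 1.1, and Section 5 proves the remaining results. The appendix in Section 6 contains a Pohozaev identity.

## 2 Index theory for even solutions

### 2.1 The indices $(i_j,\nu_j)$ with $j=0,1$

Let $X=\{\eta\in H^1:\mathcal A(\eta)<\infty\}$, so that $H^2\subset X$. By (M2), $m(D)^{-1}$ maps $H^k$ to $H^{k+2}$. Hence every solution $u$ of (1.1) lies in $H^\infty=\bigcap_kH^k$. Since $p\ge2$, all derivatives of $u^p$ are integrable. Therefore $\hat u$ is continuous and decreases faster than any power.

Let $u$ be an even solution, and set
$$L=m(D)-pu^{p-1},\qquad q(\eta)=\mathcal A(\eta)-p\int u^{p-1}\eta^2dx\quad(\eta\in X).$$
The operator $L$ is bounded below and preserves parity. Its essential spectrum lies in $[\kappa,\infty)$, and its eigenfunctions belong to $H^\infty$.

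**Definition 2.1.** We denote by $i_0$ and $\nu_0$ the number of negative eigenvalues and the nullity of $L$ on even functions. We denote by $i_1$ and $\nu_1$ the same numbers on odd functions.

Thus $i_j+\nu_j$ is the largest dimension of a subspace of $X$, of the corresponding parity, on which $q\le0$. The equation gives
$$Lu'=0,\qquad q(u)=-(p-1)\mathcal A(u)<0.\tag{2.1}$$
In particular $i_0\ge1$.

### 2.2 Monotonicity under a change of parity

Write $[\eta]_\alpha=\int|\xi|^\alpha|\hat\eta|^2d\xi\in[0,\infty]$.

**Lemma 2.1.** *Let $f_e$ and $f_o$ be the even and odd extensions of $f\in L^2(0,\infty)$. If $0<\alpha<2$, then $[f_e]_\alpha\le[f_o]_\alpha$.*

**Proof.** For $\lambda>0$, the operator $T_\lambda$ with symbol $\xi^2/(\xi^2+\lambda^2)$ is the identity minus convolution with $\frac\lambda2e^{-\lambda|x|}$. Only pairs of points on opposite sides of $0$ distinguish $f_e$ from $f_o$, so
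$$\langle T_\lambda f_o,f_o\rangle-\langle T_\lambda f_e,f_e\rangle=2\lambda\Big(\int_0^\infty e^{-\lambda x}f(x)\,dx\Big)^2\ge0.$$
The lemma follows from Tonelli's theorem and the formula
$$|\xi|^\alpha=c_\alpha\int_0^\infty\frac{\xi^2}{\xi^2+\lambda^2}\,\lambda^{\alpha-1}d\lambda,\qquad c_\alpha>0.\qquad∎$$

**Lemma 2.2.** *Let $\eta\in H^\infty$ be even with $\eta(0)=0$, and put $\eta^\#(x)=\operatorname{sgn}(x)\eta(x)$. Then $\eta^\#\in H^2$, $(\eta^\#)'(0)=0$, and $q(\eta^\#)\le q(\eta)$.*

**Proof.** Since $\eta(0)=\eta'(0)=0$, we have $\eta^\#\in H^2$ and $(\eta^\#)^{(k)}=\operatorname{sgn}(x)\eta^{(k)}$ for $k\le2$. So the potential term and the terms of order $0$, $2$ and $4$ in $q$ are the same for $\eta$ and $\eta^\#$.

If $\alpha_j<2$, Lemma 2.1 gives $[\eta]_{\alpha_j}\le[\eta^\#]_{\alpha_j}$, while $a_j\le0$ by (M1).

If $2<\alpha_j<4$, then $a_j\ge0$. The functions $(\eta^\#)'$ and $\eta'$ are the even and the odd extension of the same function. Hence Lemma 2.1 gives
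$$[\eta^\#]_{\alpha_j}=[(\eta^\#)']_{\alpha_j-2}\le[\eta']_{\alpha_j-2}=[\eta]_{\alpha_j}.$$

In all cases $a_j[\eta^\#]_{\alpha_j}\le a_j[\eta]_{\alpha_j}$. ∎

### 2.3 The difference of the two indices

**Theorem 2.1.** *If $u$ is an even solution of (1.1) with $u''(0)\ne0$, then*
$$i_0+\nu_0\le i_1+\nu_1.$$

**Proof.** Let $E\subset H^\infty$ be spanned by the even eigenfunctions of $L$ with nonpositive eigenvalues. The space
$$E^\#=\{\eta^\#:\eta\in E,\ \eta(0)=0\}$$
consists of odd functions and has dimension at least $i_0+\nu_0-1$. By Lemma 2.2, $q\le0$ on $E^\#$, and every element of $E^\#$ has zero derivative at $0$.

Since $u''(0)\neq0$, the odd function $u'$ does not belong to $E^\#$. Since $Lu'=0$, we still have $q\le0$ on $E^\#\oplus\mathbb Ru'$. This space has dimension at least $i_0+\nu_0$. ∎

## 3 The indices of Fourier positive solutions

In this section $u$ is a Fourier positive solution and $h=\hat u$. Since $u$ and $h$ are real, both are even. Equation (1.1) reads
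$$mh=h^{*p},\tag{3.1}$$
where $h^{*p}$ is the $p$-fold convolution.

**Lemma 3.1.** *We have $h>0$ everywhere. Consequently $u''(0)<0$, and $|u(x)|<u(0)$ for $x\ne0$.*

**Proof.** The set $U=\{h>0\}$ is open, symmetric and nonempty. By (3.1) it contains every sum of $p$ of its elements. The set $U+U$ contains an interval $I=(-\delta,\delta)$.

Adding pairs $\xi+(-\xi)$ as needed, we obtain $U+I\subset U$ if $p$ is odd. If $p$ is even, we first obtain $I\subset U$, and then again $U+I\subset U$. Hence $U=\mathbb R$. The other assertions follow from $u(x)=\int h(\xi)\cos(x\xi)\,d\xi$. ∎

On the hyperplane $\Pi=\{\xi_0+\dots+\xi_p=0\}$ we consider the measure
$$d\mu=h(\xi_0)\cdots h(\xi_p)\,d\xi_1\cdots d\xi_p.$$
It has positive density and is invariant under permutations of $\xi_0,\dots,\xi_p$. By (3.1), each $\xi_j$ has the marginal $m h^2\,d\xi$.

For $\eta\in X$ write $\hat\eta=\theta h$ and $\theta_j=\theta(\xi_j)$. Then
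$$\mathcal A(\eta)=2\pi\int_\Pi|\theta_0|^2d\mu,\qquad\int u^{p-1}\eta^2dx=2\pi\int_\Pi\theta_0\theta_1\,d\mu.\tag{3.2}$$
The second integral converges absolutely by the Cauchy–Schwarz inequality.

**Lemma 3.2.** *We have $(i_1,\nu_1)=(0,1)$.*

**Proof.** If $\eta\in X$ is odd, then $\theta=i\phi$ with $\phi$ real and odd. By (3.2) and the symmetry of $\mu$,
$$q(\eta)=2\pi\int_\Pi(\phi_0^2+p\,\phi_0\phi_1)\,d\mu=\frac{2\pi}{p+1}\int_\Pi(\phi_0+\dots+\phi_p)^2d\mu.\tag{3.3}$$
Hence $i_1=0$.

Suppose in addition that $L\eta=0$. Then $m\hat\eta$ is the Fourier transform of the integrable function $pu^{p-1}\eta$, so $\phi$ is continuous. By (3.3), $\phi_0+\dots+\phi_p=0$ on $\Pi$. Setting all but three variables equal to zero gives $\phi(\xi+\zeta)=\phi(\xi)+\phi(\zeta)$. So $\phi$ is linear, and $\eta\in\mathbb Ru'$. ∎

**Theorem 3.1.** *Every Fourier positive solution satisfies $(i_0,\nu_0)=(1,0)$ and $(i_1,\nu_1)=(0,1)$.*

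**Proof.** Theorem 2.1 and Lemmas 3.1 and 3.2 give $i_0+\nu_0\le1$. By (2.1), $i_0\ge1$. ∎

The vanishing of $i_1$ also controls the translates of $h$. For $\tau\in\mathbb R$ and a function $g$, write $g_\pm=g(\cdot\pm\tau)$. Put $\delta_\tau m=m_++m_--2m$.

**Lemma 3.3.** *For every $\tau\in\mathbb R$,*
$$(p-1)\int m\,(h_+-h_-)^2d\xi\le p\int\delta_\tau m\,(h^2+h_+h_-)\,d\xi.\tag{3.4}$$

**Proof.** Denote the integral on the left by $I_1$ and the one on the right by $I_2$. The function $\eta=u\sin\tau x$ is odd, and $\hat\eta=(h_--h_+)/(2i)$. Thus $\mathcal A(\eta)=\frac\pi2I_1$, and
$$I_1=\int(m_++m_-)h^2\,d\xi-2\int mh_+h_-\,d\xi.$$
By (1.1) and the identity $2\sin^2\tau x=1-\cos2\tau x$,
$$\int u^{p-1}\eta^2dx=\langle m(D)u,u\sin^2\tau x\rangle=\frac\pi2\Big(2\int mh^2d\xi-\int(m_++m_-)h_+h_-d\xi\Big)=\frac\pi2(I_1-I_2).$$
Now $q(\eta)\ge0$ gives $I_1\ge p(I_1-I_2)$, which is (3.4). ∎

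## 4 Proof of Theorem 1.1 and Corollary 1.1

**Proof of Theorem 1.1.** The proof has five steps.

**Step 1.** *Ground states exist. If $u$ is one, then the function $u^\bullet$ with Fourier transform $|\hat u|$ is also one.*

Put $N(v)=\int v^{p+1}dx$ and
$$S=\inf\big\{\mathcal A(v)\,|N(v)|^{-2/(p+1)}:v\in X,\ N(v)\ne0\big\}.$$
By (M2) and the Sobolev inequality, $S>0$.

Take a minimizing sequence with $|N(v_n)|=1$. It is bounded in $X$, and $1\le\|v_n\|_\infty^{p-1}\|v_n\|_2^2$. After translating and passing to a subsequence, we may therefore assume $v_n\rightharpoonup v\neq0$ in $X$. Put $r_n=v_n-v$. Then
$$\mathcal A(v_n)=\mathcal A(v)+\mathcal A(r_n)+o(1),\qquad N(v_n)=N(v)+N(r_n)+o(1).$$
The second relation holds because $r_n$ is bounded in $H^1$ and tends to zero locally uniformly. With $\rho=\mathcal A(v)/S\in(0,1]$, it follows that
$$1\le\rho^{(p+1)/2}+(1-\rho)^{(p+1)/2}.$$
Hence $\rho=1$, $v_n\to v$ in $X$, and $S$ is attained.

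Every minimizer has a nonzero multiple satisfying $\mathcal A=N$, and this multiple solves (1.1). On the other hand, every solution satisfies $\mathcal A(u)=N(u)$ and has action $\frac{p-1}{2(p+1)}\mathcal A(u)$. So the ground states are exactly the minimizers with $\mathcal A=N$, and they satisfy
$$\mathcal A(u)=S^{(p+1)/(p-1)}.\tag{4.1}$$

Let $u$ be a ground state. Then $u^\bullet$ is real and $\mathcal A(u^\bullet)=\mathcal A(u)$. Also
$$N(u)=2\pi\int_\Pi\hat u(\xi_0)\cdots\hat u(\xi_p)\,d\xi_1\cdots d\xi_p\le N(u^\bullet).\tag{4.2}$$
By minimality, equality holds in (4.2), and $u^\bullet$ is a ground state. In particular a Fourier positive solution exists.

For $t\in[0,1]$ we now put
$$m_t=(1-t)(1+\xi^2)+tm.$$
These symbols satisfy (M1) and (M2) with the same $\kappa$. Let $H^1_e$ be the even part of $H^1$. Let $\mathcal S\subset[0,1]\times H^1_e$ be the set of pairs $(t,u)$ such that $u$ is a Fourier positive solution for $m_t$.

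The function $(1+\xi^2)^{1/2}/m_t$ is jointly continuous and tends to zero as $|\xi|\to\infty$, uniformly in $t$. Therefore
$$t\mapsto m_t(D)^{-1}\in\mathcal L(L^2,H^1)\quad\text{is norm continuous.}\tag{4.3}$$

**Step 2.** *The set $\mathcal S$ is compact.*

Let $(t,u)\in\mathcal S$ and $h=\hat u$. Condition (M1) gives $\xi m_t'\ge2(m_t-1)$. By Lemma 6.1,
$$\frac{p-1}{p+1}\int m_th^2\ge2\int m_th^2-2\int h^2,$$
and so $\int m_th^2\le2\int h^2$. Thus $k=h/\|h\|_2$ satisfies
$$\int(1+\xi^2)k^2d\xi\le2/\kappa.\tag{4.4}$$

Let $|\tau|\le1$. For $0<\alpha\le2$, homogeneity gives $\big|\delta_\tau|\xi|^\alpha\big|\le C|\tau|^\alpha$. For $2\le\alpha\le4$, Taylor's formula gives $\big|\delta_\tau|\xi|^\alpha\big|\le C\tau^2(1+\xi^2)$. Hence there is $\sigma>0$ such that $|\delta_\tau m_t|\le C|\tau|^\sigma(1+\xi^2)$, uniformly in $t$. By (3.4), (M2) and (4.4),
$$\|k(\cdot+\tau)-k(\cdot-\tau)\|_2^2\le C|\tau|^\sigma,\tag{4.5}$$
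where $C$ does not depend on $(t,u)$.

Now take a sequence $(t_n,u_n)\in\mathcal S$, with corresponding functions $h_n$ and $k_n$. By (4.4), (4.5) and the Kolmogorov–Riesz theorem, we may assume that $t_n\to t$ and $k_n\to k$ in $L^2$. Here $k\ge0$ and $\|k\|_2=1$. By (4.4) the convergence also holds in $L^1$. Young's inequality then gives $k_n^{*p}\to k^{*p}\neq0$ in $L^2$.

By (3.1),
$$\|h_n\|_2^{1-p}=\big\|k_n^{*p}/m_{t_n}\big\|_2\longrightarrow\big\|k^{*p}/m_t\big\|_2\in(0,\infty).$$
So $h_n$ converges in $L^1\cap L^2$ to a nonzero nonnegative function, and $u_n^p$ converges in $L^2$. By (4.3), $u_n=m_{t_n}(D)^{-1}u_n^p$ converges in $H^1$, and the limit pair belongs to $\mathcal S$.

**Step 3.** *Near each point $(t_0,u_0)$, the set $\mathcal S$ is the graph of a continuous function of $t$, defined on a neighborhood of $t_0$ in $[0,1]$.*

Define $\Phi:[0,1]\times H^1_e\to H^1_e$ by
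$$\Phi(t,u)=u-m_t(D)^{-1}u^p.$$
By (4.3), $\Phi$ and $D_u\Phi$ are continuous. The operator $D_u\Phi(t_0,u_0)$ is a compact perturbation of the identity. It is injective because $\nu_0=0$ by Theorem 3.1. So the zeros of $\Phi$ near $(t_0,u_0)$ form a continuous graph $t\mapsto u_t$.

It remains to show that $h_t=\hat u_t\ge0$ for $t$ near $t_0$. The functions $h_t$ are real, and $\|h_t\|_1\le K$ for some constant $K$. Fix $R$ with
$$pK^{p-1}<\kappa(1+R^2).$$
As $t\to t_0$ we have $u_t^p\to u_0^p$ in $L^1$, so $h_t\to h_{t_0}$ uniformly. By Lemma 3.1, $h_t>0$ on $[-R,R]$ for $t$ near $t_0$.

Let $g=\max(-h_t,0)$. A negative product has at least one negative factor. Hence $m_th_t=h_t^{*p}$ implies
$$m_t\,g\le p\,g*|h_t|^{*(p-1)}.$$
Since $g$ vanishes on $[-R,R]$, integration gives $\kappa(1+R^2)\|g\|_1\le pK^{p-1}\|g\|_1$. Thus $g=0$.

**Step 4.** *The Fourier positive solution is unique.*

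By Steps 2 and 3, the number of points of $\mathcal S$ over $t$ is finite and locally constant, hence constant.

For $t=0$ the equation is $-u''+u=u^p$, with first integral $u'^2=u^2-\frac2{p+1}u^{p+1}$. An even solution with $u(0)>0$ therefore satisfies $u'(0)=0$ and $u(0)^{p-1}=(p+1)/2$. There is at most one such solution.

So there is at most one Fourier positive solution for $t=1$, and Step 1 provides one. We call it $Q$. Lemma 3.1 gives $\hat Q>0$, and Theorem 3.1 gives (ii).

**Step 5.** *Proof of (i).*

Let $u$ be a ground state. By Steps 1 and 4, $u^\bullet=Q$, so $Q$ is a ground state. Moreover $\hat u=\omega\hat Q$, where $\omega$ is continuous, $|\omega|=1$ and $\omega(-\xi)=\overline{\omega(\xi)}$.

Equality in (4.2) forces $\omega(\xi_0)\cdots\omega(\xi_p)=1$ on $\Pi$. Hence $\omega(0)=\pm1$ and $\omega(0)^{p+1}=1$. Setting all but three variables equal to zero shows that $\omega/\omega(0)$ is a continuous character of $\mathbb R$. So $u=\omega(0)Q(\cdot-x_0)$ for some $x_0$, with $\omega(0)=1$ if $p$ is even.

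The converse follows from the symmetries of (1.1). ∎

**Proof of Corollary 1.1.** For $\psi=v_1+iv_2$, Minkowski's inequality gives
$$\mathcal A(\psi)=\mathcal A(v_1)+\mathcal A(v_2)\ge S\big(\|v_1\|_{p+1}^2+\|v_2\|_{p+1}^2\big)\ge S\,\|v_1^2+v_2^2\|_{(p+1)/2}=S\|\psi\|_{p+1}^2.$$
So the complex problem has the same best constant $S$, and its ground states give equality throughout.

By Theorem 1.1, each $v_j$ is then a multiple of a translate of $Q$. Also $v_1^2$ and $v_2^2$ are linearly dependent. If both are nonzero, the two translations agree, because $|Q|$ has a unique maximum point. Thus $\psi=cQ(\cdot-x_0)$ with $c\in\mathbb C$, and the equation gives $|c|=1$.

For real $\eta\in X$, (3.2) gives
$$\langle L_-\eta,\eta\rangle=\pi\int_\Pi|\theta_0-\overline{\theta_1}|^2d\mu\ge0.$$
Since $p\ge2$, the pair $(\xi_0,\xi_1)$ has positive density on $\mathbb R^2$. So equality holds only if $\theta$ is a real constant, that is, $\eta\in\mathbb RQ$. ∎

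## 5 Proof of Theorems 1.2–1.3 and Corollary 1.2

**Proof of Theorem 1.2.** The functions $|\xi|/m$ and $\xi^2/m$ are bounded. By the Neumann series, $m(D)^{-1}\in\mathcal L(L^2,H^1)$ is analytic in $\gamma$, respectively $P$. We repeat Step 3 with this parameter and the analytic implicit function theorem. This gives a local analytic branch of Fourier positive solutions, which coincides with $Q$ by uniqueness.

Now let $\delta=\sqrt\varepsilon$ be small. In both cases $m$ is comparable to $(|\xi|-1)^2+\delta^2$ on $[-2,2]$, and $m\ge c\xi^2$ outside this interval. Hence $\int d\xi/m\le C/\delta$.

Define a test function $v$ by
$$\hat v=\delta^{-1}\mathbf 1_{\{||\xi|-1|\le\delta\}}+\mathbf 1_{\{|\xi|\le\delta\}}.$$
Then $\mathcal A(v)\le C\delta$. In the integral (4.2) for $N(v)$, we keep only the region where equally many variables are near $1$ and near $-1$, with one further variable near $0$ if $p$ is even. This region has measure at least $c\delta^p$, and the integrand there is at least $\delta^{-p}$. So $N(v)\ge c>0$, and $S\le C\delta$.

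By (4.1) and the Cauchy–Schwarz inequality,
$$\|Q\|_\infty^2=\Big(\int\hat Q\Big)^2\le\int m\hat Q^2\int\frac{d\xi}{m}\le C\delta^{\frac{p+1}{p-1}-1}=C\varepsilon^{1/(p-1)}.\qquad∎$$

**Proof of Corollary 1.2.** The equation is a Hamiltonian system with two degrees of freedom and energy
$$u'u'''-\tfrac12u''^2+\tfrac P2u'^2+\tfrac12u^2-\tfrac1{p+1}u^{p+1}.$$
The origin is hyperbolic for $P<2$, and is a saddle-focus for $|P|<2$. Its stable and unstable manifolds are two dimensional and lie in the zero energy level.

Their common tangent vectors along $Q$ correspond to solutions of $L\eta=0$ which decay exponentially at both ends. By Theorem 1.1 these form the line $\mathbb RQ'$. This is transversality in the three dimensional level.

The last assertion follows from Devaney's theorem [14], which states the following. Suppose a smooth Hamiltonian system with two degrees of freedom has a homoclinic orbit to a saddle-focus which is transversal in its energy level. Then for every $n\ge2$, the return map to a local section of that level through the orbit has a compact hyperbolic invariant set on which it is conjugate to the full shift on $n$ symbols. ∎

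**Proof of Theorem 1.3.** We replace $x\in\mathbb R$ by $n\in\mathbb Z$, the frequency line by $\mathbb R/2\pi\mathbb Z$, and both $H^1$ and $X$ by $\ell^2$. The symbol is $m=1+2\epsilon(1-\cos\xi)$, and we allow $\epsilon\ge0$. For a solution $u$, the function $\hat u$ is continuous because $u^p\in\ell^1$.

Let $u$ be Fourier positive. The proofs of $h>0$, of $|u_n|<u_0$ for $n\neq0$, and of (3.2)–(3.4) are unchanged. A continuous additive real function on the circle is zero. So (3.3) now gives $(i_1,\nu_1)=(0,0)$.

If $\eta$ is even and $\eta_0=0$, then $q(\eta^\#)=q(\eta)$, because only neighboring sites interact. As in Theorem 2.1, this yields $i_0+\nu_0\le i_1+\nu_1+1=1$. Since $q(u)<0$, we get $(i_0,\nu_0)=(1,0)$.

We now follow Section 4 with $m_t=1+2t\epsilon(1-\cos\xi)$.

- Step 1 is unchanged.
- In Step 2, the bound (4.4) is not needed because the circle is compact. Estimate (4.5) follows from (3.4) and $|\delta_\tau m_t|\le C\tau^2$.
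- In Step 3, uniform convergence already gives $h_t>0$.
- In Step 4, the equation at $t=0$ is $u_n=u_n^p$. So $u_n\in\{0,\pm1\}$, and $|u_n|<u_0$ for $n\ne0$ leaves only the unit vector at the origin.
- In Step 5, the characters of the circle correspond to integer translations.

This proves the assertions about (1.5).

Finally let $p=2$ and $x_n=u_n/\epsilon-1-1/(2\epsilon)$. Then (1.5) becomes
$$x_{n+1}+x_{n-1}=a-x_n^2,\qquad a=\frac1{4\epsilon^2}-1,$$
and $a$ ranges over $(-1,\infty)$. The ground state is homoclinic to the hyperbolic fixed point $-1-\sqrt{1+a}$. A tangency along this orbit would give a nonzero $\ell^2$ solution of the linearized recurrence. This is impossible because $\nu_0=\nu_1=0$. ∎

## 6 Appendix on the Pohozaev identity

Solutions of (1.1) may decay only algebraically, so we give a proof that needs no weighted estimates.

**Lemma 6.1.** *If $u$ is an even solution of (1.1) and $h=\hat u$, then*
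$$\int\xi m'(\xi)h^2d\xi=\frac{p-1}{p+1}\int mh^2d\xi.$$

**Proof.** Choose an even $\psi\in C_c^\infty(\mathbb R)$ with $\int\psi=1$, and let $\hat\chi=\psi$. For $r>0$ put $\psi_r=r^{-1}\psi(\cdot/r)$. We test (1.1) with $\eta_r=x\chi(rx)u'$, whose Fourier transform is $-\psi_r'*(\xi h)$.

Integration by parts and dominated convergence give, as $r\to0$,
$$\int u^p\eta_r\,dx\longrightarrow-\frac1{p+1}\int u^{p+1}dx=-\frac{2\pi}{p+1}\int mh^2d\xi.\tag{6.1}$$

Since $\psi'$ is odd, symmetrizing in the two variables gives
$$\langle m(D)u,\eta_r\rangle=-\pi\iint(\xi-\zeta)\psi_r'(\xi-\zeta)\,B(\xi,\zeta)\,h(\xi)h(\zeta)\,d\xi\,d\zeta,$$
where
$$B(\xi,\zeta)=\frac{\zeta m(\xi)-\xi m(\zeta)}{\xi-\zeta}.$$
The contribution of $|\xi|^\alpha$ to $B$ is homogeneous of degree $\alpha$ and bounded on the unit circle. So $B$ is bounded by a polynomial. Also $B(\xi,\zeta)\to\zeta m'(\zeta)-m(\zeta)$ as $\xi\to\zeta\ne0$.

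Substitute $\xi=\zeta+ry$, and use $\int y\psi'(y)\,dy=-1$. Since $h$ is continuous and rapidly decreasing, dominated convergence gives
$$\langle m(D)u,\eta_r\rangle\longrightarrow\pi\int(\xi m'-m)h^2d\xi.\tag{6.2}$$
The limits in (6.1) and (6.2) are equal, which proves the lemma. ∎
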